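\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\fd}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{lemma}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{cor}[Thm]{Corollary}
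\newtheorem{Qu}[Thm]{Question}
\newtheorem*{ThmIntro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[Thm]{Example}

\title[McKay quivers and symplectic reflection algebras]{McKay quivers and representations of symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E16, 16G20, 16S35, 16S37, 53C26}
\keywords{McKay quiver, Lusztig algebra, symplectic reflection algebra, Bogomolov inequality, hyperk\"ahler rotation}

\begin{document}

\begin{abstract}
Let $G$ be a finite group of automorphisms of a complex symplectic vector space $V$. Modules over the skew group ring $\Sym(V)*G$ are representations of the McKay quiver of $G$ with relations, and this ring is deformed by the symplectic reflection algebras $H_\kappa$. For $\dim V=2$, Kronheimer's hyperk\"ahler construction turns stable representations of the quiver into simple modules over the deformations. We extend this correspondence to all dimensions, all groups and all parameters.

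In the first part we prove that the dimension vector of a semistable representation satisfies an explicit inequality of Bogomolov type.

In the second part we show that the semistable representations for which equality holds form a category equivalent to that of all finite dimensional $H_\kappa$-modules. It follows that the parameters for which a given representation of $G$ extends to $H_\kappa$ form a finite union of rational linear subspaces. At $t=0$, every block of finite dimensional modules is Koszul and the smooth locus of every Calogero--Moser space is hyperk\"ahler.
\end{abstract}

\maketitle

\section{Introduction}

The McKay correspondence began with the observation that a quiver built from the representations of a finite group $G\subseteq\SL(2,\CC)$ describes the exceptional curves in the minimal resolution of $\CC^2/G$ \cite{McK}. Kronheimer \cite{Kr} then constructed from this quiver both the resolution and the deformations of the singularity, as different complex structures on a hyperk\"ahler quotient. In algebraic terms, rotating the complex structure turns stable modules over $\CC[x,y]*G$ into simple modules over the deformations of this ring, see \cite{CBH,CB}.

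In higher dimensions the quiver and its relations can still be written down. Buchweitz, Faber, Ingalls and Lewis \cite{BFIL} determined the McKay quivers of the reflection groups $G(r,p,n)$ and obtained the relations for any finite group from its Lusztig algebras. They point out how little is known about the link with geometry, and they ask what part these algebras play in the McKay correspondence. Kronheimer's argument meets an immediate obstacle: in dimension $2n$ there are $n(2n-1)$ commutation relations, and the complex moment map is only one linear combination of them. What remains in general is a K\"ahler quotient \cite{SI}. We show that for symplectic groups this obstacle is measured by a single number, which can be read off from the dimension vector.

Let $G\subseteq\Sp(V)$ be finite, $\dim V=2n$ and $S=\Sym(V)$. Let $\cS$ be the set of $s\in G$ for which $1-s$ has rank two, and let $P_s$ be the projection onto $\im(1-s)$ along $V^s$. Etingof and Ginzburg \cite{EG} defined deformations $H_\kappa$ of $S*G$, the symplectic reflection algebras, which include all rational Cherednik algebras. The parameter $\kappa=(t,c)$ consists of a complex number $t$ and a class function $c$ on $\cS$. We call it \emph{real} if $t\in\RR$ and $c_{s^{-1}}=\overline{c_s}$. For a representation $N$ of $G$ with character $\chi$ put
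\begin{align}
\theta_\kappa(N)&=nt\,\chi(1)+\sum_{s\in\cS}c_s\chi(s)\,,\label{Eq:theta}\\
\Delta_N(\kappa)&=-n(n-1)t^2\chi(1)-2(n-1)t\sum_{s\in\cS}c_s\chi(s)-\sum_{s,s'\in\cS}c_sc_{s'}\,a(s,s')\,\chi(ss')\,,\label{Eq:Delta}
\end{align}
where $a(s,s')=1-\frac12\tr(P_sP_{s'})$. For real $\kappa$, the function $\theta_\kappa$ is a stability parameter for the McKay quiver. We call $\Delta_N$ the \emph{discriminant} of $N$. Our main result is the following.

\begin{ThmIntro}[see Theorems \ref{Thm:Bogomolov}, \ref{Thm:Main} and \ref{Thm:Roots}]
Let $G\subseteq\Sp(V)$ be any finite group.
\begin{enumerate}
\item If $\kappa$ is real, every $\theta_\kappa$-semistable $S*G$-module $M$ satisfies $\Delta_M(\kappa)\geq0$.
\item If $\kappa$ is real, the category of finite dimensional $H_\kappa$-modules is equivalent to the category of $\theta_\kappa$-semistable $S*G$-modules $M$ with $\Delta_M(\kappa)=0$. The equivalence preserves the underlying representations of $G$, all $\Ext$ groups and their products. Simple modules correspond to stable ones. For complex $\kappa$ the same holds, with $\theta$ and $\Delta$ evaluated at the real part of a very general multiple of $\kappa$.
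\item There are a set of dimension vectors, called roots, and for each root $N$ an explicit rational linear space of parameters $\fp_N$, with the following properties. A representation of $G$ extends to $H_\kappa$ if and only if it is a sum of roots $N$ with $\kappa\in\fp_N$. Up to equivalence, the category of finite dimensional $H_\kappa$-modules depends only on which of these spaces contain $\kappa$.
\end{enumerate}
\end{ThmIntro}

Thus the finite dimensional representation theory of all the deformations is contained in that of one McKay quiver with its undeformed relations. No symplectic resolution of $V/G$, category $\mathcal O$ or classification of groups is used. An arbitrary finite group $G\subseteq\GL(\mathfrak h)$ is covered by taking $V=\mathfrak h\oplus\mathfrak h^*$. In that case $\theta$ and $\Delta$ are computed from the arrows of the McKay quiver of $\mathfrak h$, see Example \ref{Ex:GL}. The roots are characterized by the existence of stable $S*G$-modules; we do not list them.

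The proof takes place in the Lusztig algebra of the exterior algebra $\bigwedge V^*$. This algebra behaves like the algebra of endomorphism-valued forms on a hyperk\"ahler manifold, and the parameters $\kappa$ are central $2$-forms in it. Once this dictionary is set up, we follow the pattern of L\"ubke's inequality for Hermite--Einstein bundles \cite{Lu}, Simpson's correspondence between Higgs bundles and local systems \cite{Si}, and Verbitsky's theory of hyperholomorphic bundles \cite{Ve}. The passage from simple objects to whole categories is the formality argument of \cite{DGMS}, as used in \cite[\S3]{Si}.

The method has further consequences. The $\Ext$ groups between simple finite dimensional $H_\kappa$-modules satisfy the hard Lefschetz theorem, and the finite dimensional modules are described by a quiver with quadratic relations, which is Koszul on each block when $t=0$ (Theorem \ref{Thm:Quadratic}). Moreover, Kronheimer's metric generalizes to the smooth locus of every Calogero--Moser space (Theorem \ref{Thm:HK}). For wreath products such metrics come from an identification with quiver varieties of a different quiver, see \cite{EG}. For hyperk\"ahler cone metrics on germs of symplectic singularities see the recent preprint \cite{Od}.

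Let us compare this with earlier work on $H_\kappa$. Simple finite dimensional modules have been classified or counted for particular families, including symmetric groups \cite{BEG}, the groups $G(r,1,n)$ \cite{SV} and wreath products \cite{BL}. For wreath products, deformations of such modules with the parameter were studied in \cite{EM}. For general $G$, Losev showed that finite dimensional modules with $t=1$ exist only on a countable union of hyperplanes \cite{Lo1}. The derived equivalences of \cite{BK,Lo2} relate $S*G$ to a resolution or terminalization of $V/G$, and $H_\kappa$ to a quantization of it. The equivalence above is of a different kind, since one side is deformed and the other is not. To our knowledge neither it nor the inequality was known for $n>1$.

\subsection{Plan of the paper}
Section \ref{Sec:prelim} fixes notation. In Section \ref{Sec:Lusztig} we express modules, $\Ext$ groups and the discriminant through Lusztig algebras. The inequality is proved in Section \ref{Sec:Bogomolov} and the equivalence in Section \ref{Sec:Corr}, which also contains the results on quadratic relations and on Calogero--Moser spaces. Section \ref{Sec:Roots} deals with dimension vectors and ends with examples.

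\section{Preliminaries}\label{Sec:prelim}

\subsection{Groups and quivers}
We work over $\CC$. Representations and modules are finite dimensional unless stated otherwise, but $\Ext$ is always computed in the category of all modules. Inner products on representations of $G$ are Hermitian and $G$-invariant.

Let $\omega$ be the symplectic form on $V$. As $G$ lies in a maximal compact subgroup of $\Sp(V)$, it commutes with an antilinear map $j\colon V\to V$ such that $j^2=-1$ and $\omega(u,jv)$ is an inner product. Choose an orthonormal basis $e_1,\dots,e_{2n}$ with $e_{n+k}=je_k$ for $k\leq n$. Let $\eps^a$ be the dual basis and $\iota_a$ the contraction with $e_a$. We declare the monomials in the $\eps^a$ to be an orthonormal basis of $\bigwedge V^*$. Then
\[
\omega=\sum_{k=1}^n\eps^k\wedge\eps^{n+k}\,,\qquad\text{and}\qquad\Lambda=\sum_{k=1}^n\iota_{n+k}\iota_k
\]
is the adjoint of multiplication by $\omega$.

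The McKay quiver has the irreducible representations $V_i$ of $G$ as vertices, with one arrow $i\to l$ for each copy of $V_l$ in $V\otimes V_i$. A representation of this quiver is the same as a pair $(N,x)$, where $N$ is a representation of $G$ and $x\colon V\to\End(N)$ is linear and $G$-equivariant. Its dimension vector is the isomorphism class of $N$. We write $x_a=x(e_a)$.

\subsection{Symplectic reflection algebras}\label{Sub:SRA}
For $s\in\cS$ put $\omega_s(u,v)=\omega(P_su,P_sv)$. Let $\fp$ be the space of parameters. We identify $\kappa=(t,c)\in\fp$ with
\[
\kappa=t\,\omega\otimes1+\sum_{s\in\cS}c_s\,\omega_s\otimes s\ \in\ \big(\textstyle\bigwedge^2V^*\otimes\CC G\big)^G\,.
\]
The algebra $H_\kappa$ is the quotient of $T(V)*G$ by the relations $[u,v]=\kappa(u,v)$, so $H_0=S*G$. Rescaling $V$ gives $H_\kappa\cong H_{\zeta\kappa}$ for $\zeta\in\CC^*$. We write $\fd H_\kappa$ for the category of finite dimensional modules.

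We use two facts from \cite[Theorems 1.3, 1.5, 1.7 and 3.1]{EG}. First, the filtration with $V$ in degree one and $G$ in degree zero has $\operatorname{gr}H_\kappa=S*G$. Second, if $t=0$, then $H_\kappa$ is a finite module over its centre $Z_\kappa$, which is a finitely generated domain. Over the smooth locus of the \emph{Calogero--Moser space} $\Spec Z_\kappa$, the algebra $H_\kappa$ is the endomorphism algebra of a vector bundle whose fibres are the regular representation of $G$.

Define $\kappa^\dagger$ by replacing $t$ with $\bar t$ and $c_s$ with $\overline{c_{s^{-1}}}$. The real parameters are the fixed points of $\dagger$, and $\re\kappa=\frac12(\kappa+\kappa^\dagger)$. We call $\kappa$ \emph{rational} if $t\in\QQ$ and $c$, extended by zero to $G$, is a $\QQ$-linear combination of characters. The set $\cS$ is stable under $s\mapsto s^k$ for $k$ prime to $|G|$, so its indicator function is such a combination. Hence the rational parameters are a $\QQ$-form of $\fp$, and their real span is the space of real parameters.

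\subsection{Stability}
Let $\beta=(t,c)$ be real. The central element $\Lambda\beta=nt+\sum c_ss$ acts on each $V_i$ by a real scalar, and its trace on $N$ is $\theta_\beta(N)$. A pair $(N,x)$ is \emph{$\theta_\beta$-semistable} if $\theta_\beta(N)=0$ and $\theta_\beta(N')\leq0$ for all submodules $N'$. It is \emph{stable} if it is nonzero and the inequality is strict for $0\neq N'\neq N$. It is \emph{polystable} if it is a direct sum of stable pairs. The semistable pairs form an abelian category closed under extensions, whose simple objects are the stable pairs. For $\beta=0$, polystable means semisimple.

The next lemma is due to King \cite[\S6]{Ki}, who uses the opposite sign. We recall the proof because our parameters need not be integral.

\begin{lemma}\label{Lem:King}
A pair $(N,x)$ is $\theta_\beta$-polystable if and only if $N$ has an inner product for which $\frac12\sum_a[x_a^*,x_a]=\Lambda\beta$.
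\end{lemma}

\begin{proof}
Suppose that the equation holds, and let $\pi$ be the orthogonal projection onto a submodule $N'$. Then $\theta_\beta(N')=\tr(\pi\Lambda\beta)=-\frac12\sum_a\|\pi x_a(1-\pi)\|^2$. This is at most zero, with equality exactly when the orthogonal complement of $N'$ is a submodule. So $(N,x)$ is polystable.

Conversely, we may assume that $(N,x)$ is stable. Fix an inner product, and let $z_i$ be the scalar by which $\Lambda\beta$ acts on the isotypic component $N_i$. On $\Aut_G(N)$ consider
\[
\psi(g)=\tfrac14\sum_a\|gx_ag^{-1}\|^2+\sum_iz_i\log|\det(g|_{N_i})|\,.
\]
This function is invariant under scalars and under left multiplication by unitary elements. Let $h\neq0$ be self-adjoint, traceless and $G$-linear, with eigenvalues $\lambda_1<\dots<\lambda_m$. The function $r\mapsto\psi(e^{rh})$ is a nonnegative combination of exponentials plus a linear function, so it is convex. It grows exponentially as $r\to+\infty$ unless the sums of eigenspaces $N_{\leq\lambda_i}$ are submodules. In that case its linear term has slope $-\sum_{i<m}(\lambda_{i+1}-\lambda_i)\theta_\beta(N_{\leq\lambda_i})>0$. So it tends to $+\infty$ in either case.

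By convexity and compactness of the unit sphere, $\psi$ attains a minimum. After changing the inner product, the minimum is at $g=1$. The derivative there in the direction $h$ is $\tr\big(h(\Lambda\beta-\frac12\sum_a[x_a^*,x_a])\big)$, and its vanishing is the required equation.
\end{proof}

\section{Lusztig algebras of the exterior algebra}\label{Sec:Lusztig}

\subsection{Construction}
For representations $N,N'$ of $G$ put
\[
B^k(N,N')=\big(\textstyle\bigwedge^kV^*\otimes\Hom(N,N')\big)^G\,.
\]
We multiply by wedging forms and composing maps. Then $B(N)=B(N,N)$ is the Lusztig algebra $\widetilde A(G,N)$ of \cite[\S6]{BFIL} for $A=\bigwedge V^*$. The matrix trace $\tr\colon B(N)\to\bigwedge V^*$ satisfies $\tr(\phi\psi)=(-1)^{kl}\tr(\psi\phi)$ for elements of degrees $k$ and $l$.

Each $\kappa\in\fp$ defines an element of $B^2(N)$, again denoted by $\kappa$. A quiver representation on $N$ is an element $x\in B^1(N)$, and $x^2(u,v)=[x(u),x(v)]$. Thus an $H_\kappa$-module is a pair $(N,x)$ with $x^2=\kappa$.

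\begin{lemma}\label{Lem:central}
We have $\kappa\phi=\phi\kappa$ for all $\kappa\in\fp$ and $\phi\in B(N,N')$. Here $N'$ may be infinite dimensional.
\end{lemma}

\begin{proof}
The term $t\omega$ is central. By invariance of $\phi$, the form $s\phi-\phi s$ restricts to zero on $V^s$. Since $\omega_s$ is pulled back from a volume form on $V/V^s$, it follows that $\omega_s\wedge(s\phi-\phi s)=0$.
\end{proof}

For $H_\kappa$-modules $M=(N,x)$ and $M'=(N',x')$ define
\[
d\phi=x'\phi-(-1)^k\phi x\qquad\text{for }\phi\in B^k(N,N')\,.
\]
Then $d^2\phi=\kappa\phi-\phi\kappa=0$. The following is the usual Koszul description of $\Ext$.

\begin{lemma}\label{Lem:Ext}
The cohomology of $(B(N,N'),d)$ is $\Ext^*_{H_\kappa}(M,M')$, compatibly with products.
\end{lemma}

\begin{proof}
On the category of all modules $M'$, the functor $B^k(N,-)$ is represented by the projective module $Q_k=H_\kappa\otimes_{\CC G}(\bigwedge^kV\otimes N)$. So $d$ makes $Q_\bullet$ a complex. Its zeroth homology is $M$, because the $0$-cocycles are the module homomorphisms. Filter $Q_k$ by the filtration of $H_\kappa$ shifted by $k$. The term $\phi x$ lowers the filtration degree, so the associated graded complex is the Koszul complex $S\otimes\bigwedge V\otimes N$. Hence $Q_\bullet$ is a resolution of $M$. Multiplication by a cocycle defines a chain map between these resolutions that represents its class, which gives the statement on products.
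\end{proof}

\subsection{The discriminant}
Give $N$ an inner product. For $\phi\in B^k(N)$ define
\[
\phi^\dagger(v_1,\dots,v_k)=\phi(jv_1,\dots,jv_k)^*\,.
\]
This operation is antilinear, and $\phi^{\dagger\dagger}=(-1)^k\phi$. If $\psi$ has degree $l$, then $(\phi\psi)^\dagger=(-1)^{kl}\psi^\dagger\phi^\dagger$. On parameters it agrees with the operation of Section \ref{Sub:SRA}, since $\omega^\dagger=\omega$ and $\omega_s^\dagger=\omega_s=\omega_{s^{-1}}$. We use the inner product $\tr(fg^*)$ on linear maps, and the resulting one on $B(N,N')$.

Consider the symmetric bilinear form $q(\phi,\psi)=-\frac12\Lambda^2\tr(\phi\psi)$ on $B^2(N)$. It does not depend on the inner product.

\begin{lemma}\label{Lem:HR}
For $\phi,\psi\in B^2(N)$ we have $q(\phi,\psi^\dagger)=\langle\phi,\psi\rangle-\langle\Lambda\phi,\Lambda\psi\rangle$.
\end{lemma}

\begin{proof}
By sesquilinearity it suffices to treat scalar forms. For a $4$-form $\gamma$ we have $\frac12\Lambda^2\gamma=\frac18\sum_{a,b}\gamma(e_a,je_a,e_b,je_b)$. Expand $\gamma=\phi\wedge\psi^\dagger$ into its six terms. Two of them contribute $\frac12\Lambda\phi\cdot\Lambda\psi^\dagger$ each. Since the tensor $\sum_ae_a\otimes je_a$ is antisymmetric, each of the other four contributes $-\frac18\sum_{a,b}\phi(e_a,e_b)\psi^\dagger(je_a,je_b)$. Finally, $\Lambda\psi^\dagger=\overline{\Lambda\psi}$ and $\psi^\dagger(je_a,je_b)=\overline{\psi(e_a,e_b)}$.
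\end{proof}

We have $\Lambda\omega=\langle\omega,\omega\rangle=n$ and $\Lambda\omega_s=\langle\omega_s,\omega\rangle=1$, while $\langle\omega_s,\omega_{s'}\rangle=\frac12\tr(P_sP_{s'})$. So the scalar case of the lemma shows that the expression \eqref{Eq:Delta} is
\[
\Delta_N(\kappa)=q(\kappa,\kappa)\,.
\]

\begin{defi}\label{Def:pN}
Let $\fp_N\subseteq\fp$ be the space of all $\kappa$ that lie in the radical of the quadratic form $\Delta_N$ and satisfy $\theta_\kappa(N)=0$.
\end{defi}

\begin{lemma}\label{Lem:rational}
The subspace $\fp_N$ is defined over $\QQ$. In particular it is stable under $\dagger$.
\end{lemma}

\begin{proof}
Let $\kappa$ be rational. Then $\sum c_s\chi(s)\in\QQ$, and it remains to show that the last sum in \eqref{Eq:Delta} is rational. Let $D_i(g)$ be the $2i$-th elementary symmetric function of the eigenvalues of $1-g$ on $V$. We claim that
\begin{equation}\label{Eq:a}
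a(s,s')\geq0\qquad\text{and}\qquad D_2(ss')=D_1(s)D_1(s')\,a(s,s')^2\,.
\end{equation}
The planes $U=\im P_s$ and $U'=\im P_{s'}$ are $j$-stable, so they are equal or meet in zero. If they are equal, then $a(s,s')=D_2(ss')=0$. Otherwise $D_2(ss')$ is the determinant on $U\oplus U'$ of
\[
s^{-1}-s'=\begin{pmatrix}s^{-1}-1&0\\0&1-s'\end{pmatrix}\begin{pmatrix}1&P_s\\P_{s'}&1\end{pmatrix}.
\]
The operator $P_sP_{s'}$ on $U$ is self-adjoint and commutes with $j$. It is therefore the scalar $1-a(s,s')\in[0,1]$, and \eqref{Eq:a} follows.

By \eqref{Eq:a}, the summand for $(s,s')$ is a function $f(C,C',C'')$ of the conjugacy classes of $s$, $s'$ and $ss'$. It lies in the field of $|G|$-th roots of unity, because $P_s$ is a polynomial in $s$ over $\QQ$. Let $\sigma$ be the automorphism that raises these roots to the $k$-th power. The Galois conjugate $V^\sigma$ is again symplectic, with the same set $\cS$. Applying \eqref{Eq:a} to it gives $\sigma f(C,C',C'')=f(C^k,C'^k,C''^k)$. By the character formula for class multiplication constants, the number of pairs in $C\times C'$ with product in $C''$ does not change when all three classes are raised to the $k$-th power. Hence $\sigma$ fixes the sum.
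\end{proof}

\section{The Bogomolov inequality}\label{Sec:Bogomolov}

Let $(N,x)$ be a pair with an inner product. Throughout we write
\[
y=x^\dagger=\sum_{k=1}^n\big(\eps^k\otimes x_{n+k}^*-\eps^{n+k}\otimes x_k^*\big)\,,\qquad F=\tfrac12(xy+yx)\,.
\]
The rules for $\dagger$ and the definition of $\Lambda$ give
\begin{equation}\label{Eq:F}
y^\dagger=-x\,,\qquad y^2=-(x^2)^\dagger\,,\qquad F^\dagger=F\,,\qquad\Lambda F=\tfrac12\sum_a[x_a^*,x_a]\,.
\end{equation}
So Lemma \ref{Lem:King} prescribes only the contraction $\Lambda F$ of the ``curvature'' $F$. The next identity controls all of $F$.

\begin{prop}\label{Prop:identity}
Let $\alpha\in\fp$ and let $(N,x)$ be an $H_\alpha$-module. Then $\alpha\in\fp_N$. For every inner product on $N$ and every real parameter $\beta$,
\[
\|F-\beta\|^2=\|\Lambda F-\Lambda\beta\|^2+\Delta_N(\beta)\,.
\]
\end{prop}

\begin{proof}
Let $\kappa\in\fp$. By Lemma \ref{Lem:central} and the graded symmetry of the trace,
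\[
\tr(x^2\kappa)=-\tr(x\kappa x)=-\tr(x^2\kappa)\,,\qquad\tr(xy\kappa)=-\tr(y\kappa x)=-\tr(yx\kappa)\,.
\]
Hence $\tr(\alpha\kappa)=0$ and $\tr(F\kappa)=0$. Likewise $\tr\alpha=\tr(x^2)=0$, and so $\alpha\in\fp_N$. Next,
\[
4\tr(F^2)=\tr(xyxy+yxyx)+\tr(xy^2x+yx^2y)=-2\tr(x^2y^2)=2\tr(\alpha\alpha^\dagger)=0\,.
\]
Therefore $q(F-\beta,F-\beta)=q(\beta,\beta)=\Delta_N(\beta)$. Since $F-\beta$ is fixed by $\dagger$, Lemma \ref{Lem:HR} gives the result.
\end{proof}

\begin{defi}
Let $\alpha,\beta\in\fp$ with $\beta$ real. A pair $(N,x)$ with an inner product is \emph{harmonic of type $(\alpha,\beta)$} if $x^2=\alpha$ and $F=\beta$. Let $\cA(\alpha,\beta)$ be the full subcategory of $\fd H_\alpha$ formed by the $\theta_\beta$-semistable modules $M$ with $\Delta_M(\beta)=0$.
\end{defi}

Note that $\cA(\alpha,0)=\fd H_\alpha$.

\begin{Thm}\label{Thm:Bogomolov}
Let $\alpha,\beta\in\fp$ with $\beta$ real, and let $M$ be an $H_\alpha$-module.
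\begin{enumerate}
\item If $M$ is $\theta_\beta$-semistable, then $\Delta_M(\beta)\geq0$.
\item The module $M$ is harmonic of type $(\alpha,\beta)$ for some inner product if and only if it is $\theta_\beta$-polystable and $\Delta_M(\beta)=0$.
\item The objects of $\cA(\alpha,\beta)$ are the iterated extensions of harmonic modules of type $(\alpha,\beta)$. This category is abelian, and its simple objects are its stable objects.
\end{enumerate}
\end{Thm}

\begin{proof}
If $M$ is polystable, Lemma \ref{Lem:King} and \eqref{Eq:F} give an inner product with $\Lambda F=\Lambda\beta$. Then $\Delta_M(\beta)=\|F-\beta\|^2$ by Proposition \ref{Prop:identity}. This proves (1) for polystable modules, as well as the ``if'' part of (2). If $M$ is harmonic, it is polystable by Lemma \ref{Lem:King}, and $\Delta_M(\beta)=0$ by the proposition.

A semistable module has a filtration with stable factors, and $\Delta_M(\beta)$ is additive in $M$. This gives (1) in general. It also shows that $\Delta_M(\beta)$ vanishes if and only if it vanishes for each stable factor, which gives (3).
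\end{proof}

\section{The correspondence}\label{Sec:Corr}

\subsection{K\"ahler identities}
Let $(N,x)$ and $(N',x')$ be harmonic of the same type. On $B=B(N,N')$ we have the differential $d$ and a second operator
\[
\delta\phi=y'\phi-(-1)^k\phi y\qquad\text{for }\phi\in B^k\,.
\]
Both satisfy the graded Leibniz rule. By \eqref{Eq:F} and Lemma \ref{Lem:central},
\begin{equation}\label{Eq:anticommute}
d^2=\delta^2=d\delta+\delta d=0\,.
\end{equation}
Put $\square=dd^*+d^*d$ and $\cH=\ker\square$.

\begin{lemma}\label{Lem:Kaehler}
\begin{enumerate}
\item We have $[\Lambda,\delta]=d^*$, $[\Lambda,d]=-\delta^*$ and $\square=\delta\delta^*+\delta^*\delta$.
\item For every $\lambda\in\CC$, the maps
\[
(B,\,d+\lambda\delta)\longleftarrow(\ker\delta,\,d)\longrightarrow(\ker\delta/\im\delta,\,0)
\]
are quasi-isomorphisms of complexes. All three have cohomology $\cH$.
\item Multiplication by $\omega^i$ is a bijection $\cH^{n-i}\to\cH^{n+i}$.
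\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define $D_af=x_a'f-fx_a$ on $\Hom(N,N')$. Then
\[
d=\sum_a\eps^aD_a\,,\qquad\delta=\sum_k\big(\eps^kD_{n+k}^*-\eps^{n+k}D_k^*\big)\,.
\]
The first two identities follow from $[\Lambda,\eps^k]=\iota_{n+k}$ and $[\Lambda,\eps^{n+k}]=-\iota_k$. Substituting them and using \eqref{Eq:anticommute}, we find that $dd^*+d^*d$ and $\delta\delta^*+\delta^*\delta$ both equal $d\Lambda\delta-\delta\Lambda d-d\delta\Lambda-\Lambda d\delta$.

(2) The same substitution gives $d\delta^*+\delta^*d=0$. Thus $d,\delta,d^*,\delta^*$ commute with $\square$ and vanish on $\cH$. On an eigenspace of $\square$ with nonzero eigenvalue they satisfy the relations of a nondegenerate Clifford algebra of rank four. The simple module of this algebra has a basis $v,dv,\delta v,d\delta v$. Hence
\[
B=\cH\oplus K\oplus dK\oplus\delta K\oplus d\delta K
\]
for a graded subspace $K$ on which $d\delta$ is injective. It follows that $\im\delta=\delta K\oplus d\delta K$ and $\ker\delta=\cH\oplus\im\delta$. Each of the three complexes is therefore the direct sum of $\cH$ and an acyclic complex, and the two maps are the identity on $\cH$.

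(3) Let $L$ be multiplication by $\omega$. It commutes with $d$, and the adjoint of $[\Lambda,d]=-\delta^*$ is $[L,d^*]=\delta$. Hence $[L,\square]=d\delta+\delta d=0$. Since $L^i\colon\bigwedge^{n-i}V^*\to\bigwedge^{n+i}V^*$ is a $G$-equivariant bijection, the claim follows.
\end{proof}

\subsection{The equivalence}
For full subcategories of two module categories we write $\approx$ for a $\CC$-linear equivalence that preserves the underlying representations of $G$, all $\Ext$ groups and their products.

\begin{prop}\label{Prop:rotation}
For all real parameters $a,b,\beta$ we have $\cA(a+ib,\beta)\approx\cA(\beta+ib,-a)$.
\end{prop}

\begin{proof}
Put $\alpha=a+ib$. If $(N,x)$ is harmonic of type $(\alpha,\beta)$, then
\[
(x+\lambda y)^2=\alpha+2\lambda\beta-\lambda^2\alpha^\dagger=:\alpha_\lambda\,.
\]
Set $\hat x=(x+y)/\sqrt2$, so that $\hat y=(y-x)/\sqrt2$. Then $\hat x^2=\frac12\alpha_1=\beta+ib$ and $\hat F=\frac12(y^2-x^2)=-a$. The same computation with $x=(\hat x-\hat y)/\sqrt2$ goes in the other direction. So $x\mapsto\hat x$ is a bijection from harmonic pairs of type $(\alpha,\beta)$ to harmonic pairs of type $(\beta+ib,-a)$.

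To deal with extensions we introduce a category $\cT$. Its objects are triples $T=(N,x,\xi)$, where $(N,x)$ is an orthogonal sum of harmonic pairs $N_1,\dots,N_m$ of type $(\alpha,\beta)$, and
\[
\xi\in\bigoplus_{p<r}B^1(N_r,N_p)\,,\qquad\delta\xi=0\,,\qquad d\xi+\xi^2=0\,.
\]
For two objects let $C(T,T')$ be $\ker\delta\subseteq B(N,N')$ with the differential
\[
\phi\longmapsto d\phi+\xi'\phi-(-1)^k\phi\xi\,.
\]
Here $d$ and $\delta$ are formed with $x$ and $x'$. The morphisms of $\cT$ are the $0$-cocycles.

For $\lambda\in\CC$ we have $(x+\lambda y+\xi)^2=\alpha_\lambda$, so $\Phi_\lambda T=(N,x+\lambda y+\xi)$ is an $H_{\alpha_\lambda}$-module. Since $\lambda\delta$ vanishes on $C(T,T')$, the latter is a subcomplex of the complex $B(N,N')$ of Lemma \ref{Lem:Ext} for $\Phi_\lambda T$ and $\Phi_\lambda T'$. Filter both complexes by giving the block $B(N_r,N'_p)$ the weight $r-p$. The terms involving $\xi$ or $\xi'$ raise the weight. By Lemma \ref{Lem:Kaehler}(2), the inclusion is a quasi-isomorphism on the associated graded complexes. The filtration is finite, so
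\begin{equation}\label{Eq:qis}
H^*C(T,T')\cong\Ext^*_{H_{\alpha_\lambda}}(\Phi_\lambda T,\Phi_\lambda T')\,,
\end{equation}
compatibly with products. In degree zero this says that the functor $\Phi_\lambda$ is fully faithful.

An extension of $\Phi_\lambda T$ by $\Phi_\lambda T'$ is obtained by adding a cocycle $\eta\in B^1(N,N')$ as the off-diagonal block on $N'\oplus N$. Cohomologous cocycles give isomorphic modules. By \eqref{Eq:qis} we may therefore take $\eta\in C(T,T')$. Then $(N'\oplus N,\,x'\oplus x,\,\xi'+\xi+\eta)$ is an object of $\cT$, and $\Phi_\lambda$ maps it to the given extension. So the essential image of $\Phi_\lambda$ consists exactly of the iterated extensions of modules $(N,x+\lambda y)$ with $(N,x)$ harmonic of type $(\alpha,\beta)$.

By Theorem \ref{Thm:Bogomolov}(3), this image is $\cA(\alpha,\beta)$ for $\lambda=0$. For $\lambda=1$ it is $\cA(\beta+ib,-a)$, after the action of $V$ is divided by $\sqrt2$. Neither functor changes $N$, and \eqref{Eq:qis} identifies the $\Ext$ groups.
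\end{proof}

We say that a statement holds for \emph{very general} $\zeta\in\CC$ if it holds outside countably many real lines through the origin. If $\mathfrak l\subseteq\fp$ is a $\dagger$-stable subspace and $\kappa\in\fp$, then for very general $\zeta$
\begin{equation}\label{Eq:general}
\kappa\in\mathfrak l\iff\re(\zeta\kappa)\in\mathfrak l\,.
\end{equation}
Indeed, the $\zeta$ that satisfy the right hand side form a real subspace of $\CC$, which is all of $\CC$ exactly when $\kappa\in\mathfrak l$.

\begin{Thm}\label{Thm:Main}
Let $\kappa\in\fp$ and let $\beta=\re(\zeta\kappa)$ with $\zeta$ very general. If $\kappa$ is real, one may also take $\beta=\kappa$. Then
\[
\fd H_\kappa\ \approx\ \cA(0,\beta)=\{M\in\fd S*G:\ M\text{ is $\theta_\beta$-semistable and }\Delta_M(\beta)=0\}\,.
\]
Simple $H_\kappa$-modules correspond to $\theta_\beta$-stable modules.
\end{Thm}

\begin{proof}
Proposition \ref{Prop:rotation} with $a=b=0$ gives $\cA(0,\beta)\approx\cA(\beta,0)=\fd H_\beta$. This settles the real case.

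In general, we may assume that \eqref{Eq:general} holds for each of the countably many spaces $\fp_N$. Write $\zeta\kappa=\beta+i\beta'$ with $\beta'$ real. Rescaling and Proposition \ref{Prop:rotation} give
\[
\fd H_\kappa\approx\cA(-\beta'+i\beta,0)\approx\cA(i\beta,\beta')\,.
\]
If $M$ is an $H_{i\beta}$-module, then $\beta\in\fp_M$ by Proposition \ref{Prop:identity}. Hence $\kappa\in\fp_M$, and so $\beta'\in\fp_M$. Thus $\theta_{\beta'}(M)=\Delta_M(\beta')=0$ for every $H_{i\beta}$-module $M$, and in particular for all submodules of a given one. Therefore $\cA(i\beta,\beta')=\fd H_{i\beta}\approx\fd H_\beta$, and the real case applies. The last statement follows from Theorem \ref{Thm:Bogomolov}(3).
\end{proof}

\subsection{Quiver and relations for $\fd H_\kappa$}
Let $L_1,\dots,L_r$ be pairwise non-isomorphic simple $H_\kappa$-modules. Put $L=\bigoplus L_i$, $E=\Ext^*_{H_\kappa}(L,L)$ and $R=E^0=\CC^r$. Let $\cN$ be the category of pairs $(X,\eta)$, where $X$ is a finite dimensional right $R$-module and $\eta\colon X\to X\otimes_RE^1$ is an $R$-linear map with two properties:
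\begin{itemize}
\item $X$ has a finite filtration by $R$-submodules with $\eta(X_i)\subseteq X_{i-1}\otimes_RE^1$;
\item the $E$-linear extension of $\eta$ to $X\otimes_RE$ has square zero.
\end{itemize}
These are the nilpotent representations of the $\Ext$ quiver of the $L_i$, with the homogeneous quadratic relations dual to the product $E^1\otimes_RE^1\to E^2$.

\begin{Thm}\label{Thm:Quadratic}
Let $\kappa=(t,c)$ be any parameter.
\begin{enumerate}
\item Multiplication by $\omega^i$ is a bijection $E^{n-i}\to E^{n+i}$.
\item The category of $H_\kappa$-modules with composition factors among the $L_i$ is equivalent to $\cN$. If $M$ corresponds to $(X,\eta)$, then $\Ext^*(L,M)=H^*(X\otimes_RE,\eta)$.
\item Suppose that $t=0$ and that the $L_i$ are all the simple modules annihilated by a maximal ideal $\mathfrak m\subseteq Z_\kappa$. Then $E$ is Koszul, and hence so is the quadratic algebra that defines $\cN$.
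\end{enumerate}
\end{Thm}

\begin{proof}
By Theorem \ref{Thm:Bogomolov}(2), the semisimple $H_\kappa$-modules are the harmonic modules of type $(\kappa,0)$. So (1) follows from Lemmas \ref{Lem:Ext} and \ref{Lem:Kaehler}(3).

For (2), form $\cT$ as in Proposition \ref{Prop:rotation}, using only direct sums of the $L_i$. The functor $\Phi_0$ identifies it with the module category in question. The maps in Lemma \ref{Lem:Kaehler}(2) are multiplicative, so $\ker\delta/\im\delta$ is $\Ext$ with its product. Send $(N,x,\xi)$ to $X=\Hom_{H_\kappa}(L,(N,x))$, with $\eta$ the class of $\xi$ modulo $\im\delta$. By the filtration argument used for \eqref{Eq:qis}, the projection of $C(T,T')$ onto $\ker\delta/\im\delta$, with differential $\phi\mapsto\eta'\phi-(-1)^k\phi\eta$, is a quasi-isomorphism. The $0$-cocycles of the target are the morphisms in $\cN$, and its first cohomology classifies the extensions in $\cN$. As before, the functor is therefore fully faithful and its image is closed under extensions. Every object of $\cN$ is an iterated extension of objects with $\eta=0$, so the functor is an equivalence. Taking $T=L$ gives the formula for $\Ext$.

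For (3), let $C_0=R$, and let $C_p\subseteq(E^1)^{\otimes_Rp}$ be the common kernel of the $p-1$ maps that multiply two adjacent factors. Iterating $\eta$ identifies $\cN$ with the category of finite dimensional right comodules over $C=\bigoplus C_p$. Since $R$ is semisimple, $C$ is an injective comodule. Let $M_p$ be the module corresponding to $C_0\oplus\dots\oplus C_p$.

By the Artin--Rees lemma, the $\mathfrak m$-power torsion part of an injective $H_\kappa$-module is injective. It is a union of finite dimensional modules with composition factors among the $L_i$. So every class in $\Ext^i(L,M_p)$ with $i>0$ is killed by an embedding of $M_p$ into such a finite dimensional module $M'$. By injectivity of $C$, the inclusion $M_p\to M_{p'}$ factors through $M'$ for large $p'$. Hence
\[
H^i(C\otimes_RE,\eta)=\varinjlim\Ext^i(L,M_p)=0\qquad\text{for }i>0\,,
\]
while $H^0=C_0$. This says that $\dots\to C_2\otimes_RE\to C_1\otimes_RE\to E$ is a linear projective resolution of $R$.
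\end{proof}

\subsection{Calogero--Moser spaces}
Let $t=0$ and let $N$ be the regular representation. The representation space $B^1(N)$ of the McKay quiver is a quaternionic Hermitian space, with quaternionic structure $\dagger$. The unitary $G$-automorphisms of $N$ modulo scalars act on it. Up to constants, the real and complex moment maps are $\Lambda F$ and $\Lambda(x^2)$. Let $\mathfrak M_\kappa$ be the quotient of the set of points with trivial stabilizer that satisfy $\Lambda F=0$ and $\Lambda(x^2)=\Lambda\kappa$. It is a hyperk\"ahler manifold \cite{HKLR}. By Lemma \ref{Lem:King} and \cite[\S6]{Ki}, it is the moduli space of simple pairs $(N,x)$ with $\Lambda(x^2)=\Lambda\kappa$. For $n=1$ this is Kronheimer's construction.

\begin{Thm}\label{Thm:HK}
For every $\kappa=(0,c)$, the smooth locus of $\Spec Z_\kappa$ is an injectively immersed hyperk\"ahler submanifold of $\mathfrak M_\kappa$.
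\end{Thm}

\begin{proof}
By Section \ref{Sub:SRA}, the smooth locus carries a family of pairwise non-isomorphic simple modules $M=(N,x)$. This gives an injective holomorphic map to $\mathfrak M_\kappa$. By Morita equivalence, the tangent space of the smooth locus at $M$ is $\Ext^1(M,M)$.

Choose $x$ harmonic of type $(\kappa,0)$. The tangent space of $\mathfrak M_\kappa$ is then $\{\xi\in B^1(N):d^*\xi=\Lambda d\xi=0\}$, and the differential of our map is the inclusion of the subspace $\cH^1$. On $B^1(N)$ we have $d^*=\Lambda\delta$, so $\cH^1=\ker d\cap\ker\delta$. This space is stable under $\dagger$, because $(d\xi)^\dagger=-\delta(\xi^\dagger)$ and $(\delta\xi)^\dagger=d(\xi^\dagger)$. Thus the map is an immersion with quaternionic tangent spaces, and the three K\"ahler structures of $\mathfrak M_\kappa$ restrict to it.
\end{proof}

\section{Dimension vectors}\label{Sec:Roots}

\subsection{Roots}

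\begin{defi}
A dimension vector $N$ is a \emph{root} if there is a $\theta_\beta$-stable $S*G$-module with dimension vector $N$ for some real $\beta\in\fp_N$.
\end{defi}

By Proposition \ref{Prop:identity} and Theorem \ref{Thm:Main}, the roots are exactly the dimension vectors of the simple modules of the algebras $H_\kappa$, as $\kappa$ runs through $\fp$.

\begin{Thm}\label{Thm:Roots}
\begin{enumerate}
\item A representation of $G$ extends to an $H_\kappa$-module if and only if it is a sum of roots $N_i$ with $\kappa\in\fp_{N_i}$ for all $i$. In particular, the set of such $\kappa$ is a finite union of rational linear subspaces of $\fp$.
\item Let $N$ be a root. The set of $\kappa$ for which $N$ extends to a simple $H_\kappa$-module is the complement in $\fp_N$ of finitely many proper rational linear subspaces.
\item If $\kappa\in\fp_N\Leftrightarrow\kappa'\in\fp_N$ for all roots $N$, then $\fd H_\kappa\approx\fd H_{\kappa'}$.
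\end{enumerate}
\end{Thm}

\begin{proof}
Fix a root $N$. Let $X\subseteq\fp_N$ be the set of parameters for which $N$ extends to a module, and let $Y\subseteq\fp_N$ be the set for which it does not extend to a simple module. Both are constructible by Chevalley's theorem. Write $X_\RR$ and $Y_\RR$ for their sets of real points.

By Theorem \ref{Thm:Main}, a real $\beta\in\fp_N$ lies in $X$ if and only if some $S*G$-module structure on $N$ is $\theta_\beta$-semistable. It lies outside $Y$ if and only if some such structure is stable. For a given structure these conditions are systems of weak, respectively strict, inequalities between $\theta_\beta(N')$ and $0$. Only finitely many dimension vectors $N'$ can occur. Hence $X_\RR$ and $Y_\RR$ are closed, and each is a union of faces of a finite arrangement of rational hyperplanes in $\fp_N$. Since $N$ is a root, the open complement of $Y_\RR$ is nonempty, and it is contained in $X_\RR$.

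Now let $\mathfrak l\subseteq\fp_N$ be a rational subspace. A constructible set that contains a nonempty open subset of $\mathfrak l_\RR$ contains a Zariski dense open subset of $\mathfrak l$, and so a dense subset of $\mathfrak l_\RR$. Applying this to $X$ and $\mathfrak l=\fp_N$, we see that $X$ contains all real points of $\fp_N$. Applying it to $Y$ and the span of a face contained in $Y_\RR$, we see that $Y_\RR$ is a finite union of proper rational subspaces.

By Theorem \ref{Thm:Main}, a complex $\kappa\in\fp_N$ lies in $X$, respectively $Y$, if and only if $\re(\zeta\kappa)$ does for very general $\zeta$. With \eqref{Eq:general} this proves (2) and shows that $X=\fp_N$. The ``if'' part of (1) follows by taking direct sums. The ``only if'' part follows from Proposition \ref{Prop:identity} applied to the composition factors.

For (3), Theorem \ref{Thm:Main} and \eqref{Eq:general} allow us to assume that $\kappa$ and $\kappa'$ are real. The dimension vector of a simple $H_\kappa$-module is a root $N$ with $\kappa\in\fp_N$, and then $\kappa'\in\fp_N$. So $\theta_{\kappa'}$ and $\Delta(\kappa')$ vanish on all $H_\kappa$-modules, and the same holds with the two parameters exchanged. By Proposition \ref{Prop:rotation},
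\[
\fd H_\kappa=\cA(\kappa,\kappa')\approx\cA(\kappa',-\kappa)=\fd H_{\kappa'}\,.\qedhere
\]
\end{proof}

Let $G\subseteq\GL(\mathfrak h)$ be a complex reflection group, $V=\mathfrak h\oplus\mathfrak h^*$ and $e=|G|^{-1}\sum_g g$. A parameter $c$ is called \emph{aspherical} if $e$ generates a proper two-sided ideal of $H_{1,c}$. The aspherical parameters were computed for $G(r,1,n)$ in \cite{DG}. In general they are known to be contained in a finite union of hyperplanes \cite[Appendix]{BET}.

\begin{cor}
For every complex reflection group, the set of aspherical parameters is a finite union of rational affine subspaces.
\end{cor}

\begin{proof}
By \cite[Theorem 4.1]{BE}, $c$ is aspherical if and only if, for some parabolic subgroup $G'\subseteq G$, the algebra $H_{1,c}$ of $(G',\mathfrak h/\mathfrak h^{G'})$ has a nonzero finite dimensional module without $G'$-invariants. By Theorem \ref{Thm:Roots}(1), the set is therefore a countable union of rational affine subspaces. It is also constructible, by generic freeness applied to the family $H_{1,c}/H_{1,c}eH_{1,c}$ over each irreducible subvariety of parameters. An irreducible complex variety is not a countable union of proper closed subsets. So each irreducible component of the closure of the set is one of these affine subspaces.
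\end{proof}

\subsection{Examples}

\begin{example}
For $n=1$ we have $\bigwedge^4V^*=0$, so the discriminant vanishes identically and $\fp_N$ is the hyperplane $\theta_\kappa(N)=0$. On simple objects, Theorem \ref{Thm:Main} is the classical correspondence recalled in the introduction.
\end{example}

\begin{example}\label{Ex:GL}
Let $G\subseteq\GL(\mathfrak h)$ be any finite group and $V=\mathfrak h\oplus\mathfrak h^*$, with $j$ exchanging the summands. Then $\cS$ is the set of pseudo-reflections, and $P_s$ restricts to $p_s=(1-s)/(1-\det_{\mathfrak h}s)$ on $\mathfrak h$. Let $\gamma_i$ be the scalar by which $\sum_sc_s(1-\det_{\mathfrak h}s)^{-1}s$ acts on $V_i$. The operator $t+\sum_sc_s\,p_s\otimes s$ acts on a summand $V_l$ of $\mathfrak h\otimes V_i$ by $t+\gamma_i-\gamma_l$. Taking the traces of this operator and of its square, we find
\begin{align*}
\theta_\kappa(V_i)&=\sum_{i\to l}(t+\gamma_i-\gamma_l)\dim V_l\,,\\
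\Delta_{V_i}(\kappa)&=\sum_{i\to l}(t+\gamma_i-\gamma_l)^2\dim V_l-\frac{\theta_\kappa(V_i)^2}{\dim V_i}\,.
\end{align*}
The sums run over the arrows that start at $i$ in the McKay quiver of $\mathfrak h$. For $G(r,p,n)$ these arrows are the moves of boxes described in \cite{BFIL}.

A $\Sym(\mathfrak h)*G$-module is an $S*G$-module on which $\mathfrak h^*$ acts by zero, so Theorem \ref{Thm:Bogomolov} applies to it. For such a module, $x+y$ lets $v\in\mathfrak h$ act by $x(v)$ and $jv$ by $-x(v)^*$, and $(x+y)^2=2F$. Hence, for real $\kappa$, the module is $\theta_\kappa$-polystable with $\Delta(\kappa)=0$ if and only if it is the restriction of a unitary module over the rational Cherednik algebra $H_\kappa$. Here unitary means that $-jv$ is adjoint to $v$ for all $v\in\mathfrak h$.
\end{example}

If $\theta_\kappa(N)=0$, we can eliminate $t$ from \eqref{Eq:Delta}. The inequality $\Delta_N(\kappa)\geq0$ then takes the form
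\begin{equation}\label{Eq:Bog}
\frac{n-1}{n}\Big(\sum_sc_s\chi(s)\Big)^2\ \geq\ \chi(1)\sum_{s,s'}c_sc_{s'}\,a(s,s')\,\chi(ss')\,.
\end{equation}

\begin{example}
Let $G=S_3$ act on two copies of its reflection representation, and let $c\neq0$. Here $a(s,s')=\frac34$ for $s\neq s'$, and \eqref{Eq:Bog} reads
\[
\chi\big((12)\big)^2\geq\chi(1)\,\chi\big((123)\big)\,.
\]
Equality holds for the regular representation, which occurs at $t=0$. It also holds for the characters with values $(r^2,\pm r,1)$ on $1,(12),(123)$, where $3\nmid r$. These are the characters of the finite dimensional simple modules found in \cite{BEG}.
\end{example}

\begin{example}
Let $G$ be the binary icosahedral group, $U_k=\Sym^{k-1}\CC^2$ and $V=U_4$. This group preserves no Lagrangian subspace, so $H_\kappa$ is not a rational Cherednik algebra. The set $\cS$ is the class of the $20$ elements of order three. A direct computation gives
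\[
\begin{array}{|c|cccc|}\hline
N&U_1&U_2&U_3&U_4\\\hline
\sum_s\chi(s)&20&-20&0&20\\
\sum_{s,s'}a(s,s')\chi(ss')&200&100&-60&-40\\\hline
\end{array}
\]
So \eqref{Eq:Bog} is an equality for $U_1\oplus U_4$ and for $U_2\oplus U_3$. In each case the two vertices are joined by arrows in both directions. A module with a single nonzero arrow satisfies the relations, and it is stable for one of the two directions. Solving $\theta_\kappa=0$ and applying Theorem \ref{Thm:Main}, we obtain simple modules of dimension five over $H_{1,-1/4}$ and over $H_{1,1/2}$.
\end{example}

For $n=1$ the roots are recognized by the quadratic form of the McKay quiver. We do not know an analogue of this in higher dimensions.

\begin{Qu}
Can the roots of $G\subseteq\Sp(V)$ be determined from the McKay quiver and the character table by a combinatorial procedure?
\end{Qu}

\end{document}
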